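# The Gaussian free field limit for symmetric unimodal gradient models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbour gradient model in dimension $d\ge2$ with an even potential $V$ that is nondecreasing on $[0,\infty)$. We assume only that $e^{-V}$ decays slightly faster than $1/|s|$. On the torus, we prove that the covariance is bounded above and below by multiples of that of the discrete Gaussian free field (GFF). We also prove that almost every ergodic component of every torus limit scales to a nondegenerate GFF. For convex $V$ the torus limit is unique. This settles the zero-tilt GFF conjecture for all even convex potentials, including uniformly random Lipschitz functions on $\mathbb Z^d$.

## 1. Results

Fix $d\ge 2$ and write $\rho=e^{-V}$. We assume:

**(A)** $V:\mathbb R\to[0,\infty]$ is even and nondecreasing on $[0,\infty)$, $V(0+)=V(0)=0$, and $\rho(s)\le C|s|^{-\beta}$ for some $\beta>1$.

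No continuity or convexity is required. Up to an additive constant, (A) covers every nonconstant even convex potential that is finite near $0$. An example is the *hammock* potential, equal to $0$ on $(-1,1)$ and $\infty$ elsewhere. It also covers $|s|^p$ for all $p>0$ and the Cauchy potential $\log(1+s^2)$.

Let $T=(\mathbb Z/N\mathbb Z)^d$, with $N$ even and sufficiently large. For an edge $e=(x,x+e_j)$ put $\nabla_e\phi=\nabla_j\phi(x)=\phi_{x+e_j}-\phi_x$ and $\eta_e=\nabla_e\phi$. On heights modulo constants, define
$$\mu_N(d\phi)=Z_N^{-1}\prod_e\rho(\eta_e)\,d\phi .$$
A *torus state* is a subsequential local limit of the laws of $\eta$ under $\mu_N$.

For $g\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ and a positive definite matrix $\bar a$, put
$$F_\varepsilon(g)=\varepsilon^{d/2}\sum_{x,j}g_j(\varepsilon x)\nabla_j\phi(x),\qquad 
\sigma_{\bar a}^2(g)=\sup_{u\in C_c^\infty}\int(2g\cdot\nabla u-\nabla u\cdot\bar a\nabla u).$$
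Thus $\sigma_{\bar a}^2(g)=\langle \operatorname{div}g,(-\nabla\cdot\bar a\nabla)^{-1}\operatorname{div}g\rangle$. A measure *scales to the GFF with matrix $\bar a$* if $F_\varepsilon(g)\Rightarrow N(0,\sigma^2_{\bar a}(g))$ as $\varepsilon\to0$ for every $g$. Joint convergence follows by linearity.

**Theorem 1.** Assume (A). There are $c,C>0$, independent of $N$, such that for every $f:T\to\mathbb R$ with $\sum f=0$,
$$c\,\langle f,(-\Delta)^{-1}f\rangle\le \operatorname{Var}_{\mu_N}\langle f,\phi\rangle\le C\,\langle f,(-\Delta)^{-1}f\rangle .$$
In particular, $\operatorname{Var}(\phi_x-\phi_y)$ is bounded for $d\ge3$, and is of order $\log(1+|x-y|)$ for $d=2$.

**Theorem 2.** Assume (A). Torus states exist. Almost every ergodic component of any torus state scales to the GFF with some positive definite matrix.

**Theorem 3.** If $V$ is also convex, then $\mu_N$ converges locally to Sheffield's ergodic zero-slope Gibbs measure $\mu_V$. This measure scales to the GFF with a positive scalar matrix.

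### Previous results

**Fluctuations.** Brascamp, Lieb and Lebowitz [BLL] conjectured in 1975 that heights are localized in dimension three for very general potentials. They proved this for uniformly convex ones. The strongest later results are:

- Magazinov and Peled [MaP], on the torus, for convex $V$ with $V''>0$ almost everywhere;
- Dario [D], on the torus, for $C^2$ convex $V$ with polynomially growing $V''$;
- Sellke [Se], on general graphs, when $V'(s)\ge\min(\epsilon s,(1+\epsilon)/s)$.

Sellke records the general convex case as open. None of these results covers the hammock potential or $(|s|-1)_+$. Miłoś and Peled [MiP] proved the two-dimensional lower bound for a wide class that includes the hammock.

**Scaling limits.** The GFF limit is conjectured to be universal; see [Sh, AW, BCS]. The main known cases are:

- uniformly convex potentials [NS, GOS], and perturbative regimes such as [CD];
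- Gaussian mixtures with mixing measure compactly supported in $(0,\infty)$ [BS];
- $V(s)=(1+s^2)^\alpha$ with $0<\alpha<1/2$ [Y];
- $V(s)=\sqrt{\delta+s^2}$ with $\delta\ge0$, including $|s|$, by Armstrong and Wu [AW];
- $C^2$ potentials with $V'(s)\ge\alpha s$ and bounded $V''$, by Buchholz, Cotar and Schweiger [BCS].

A September 2026 preprint [O] announces the GFF and SLE$_4$ limits for the hammock potential in planar domains of the triangular lattice.

### What is new

Theorems 1–3 need no ellipticity, smoothness or Gaussian-mixture hypothesis, and they hold in every dimension $d\ge2$. Theorem 1 proves the localization conjecture on the torus for all potentials satisfying (A). To my knowledge, the scaling limit is new even for $s^4$, for $|s|^p$ with $p<1$, for the Cauchy potential, and for the hammock in $d\ge3$.

We do not treat nonzero tilt, nonmonotone potentials or Dirichlet boundary conditions. For nonconvex $V$ we treat only components of torus states. Passing to components is necessary, because phases can coexist [BK].

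### Method and credit

Our first step resembles an idea of Hosseini [H]. He handles $\ell_p$ and heavy-tailed priors, which are not log-concave, through the Poisson structure of infinitely divisible laws. Their tails are read from the intensity measure and balanced against the growth of other terms.

On a graph with cycles the convolution structure is lost, but there is a multiplicative analogue. The weight $e^{-V(s)}$ is the probability that a Poisson process of intensity $dV$ has no point in $(0,|s|]$. Conditioning on the first point on each edge turns every model into a uniform measure on a polytope. We prove an elliptic estimate on this polytope, with polynomially growing local constants that the tails absorb.

Several other ingredients have precedents.

- Conditioning on mixing variables follows [BS], and the layer-cake form of our mixture is noted in [BCS].
- The homogenization viewpoint is due to Helffer–Sjöstrand and [NS].
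- Variance bounds from the Neumann problem on a convex body appear in [K].
- Chessboard estimates were applied to these surfaces in [MiP, MaP].
- The constant announced in [O] is also described by a stationary tangent flux. We use no result from that work.

The main new step is Proposition 6.

**Notation.** $B_n(x)$ is the lattice cube of radius $n$ about $x$. $\mathcal E(\Lambda)$ is the set of edges with an endpoint in $\Lambda$. Constants never depend on $N$.

## 2. Poisson walls

After a change on a null set, $\rho$ is right-continuous on $[0,\infty)$. Let $\nu$ be the probability measure on $(0,\infty)$ with $\nu((s,\infty))=\rho(s)$. Extend $\mu_N$ to
$$\mu_N(d\phi,dr)=Z_N^{-1}\prod_e \mathbf 1\{|\eta_e|<r_e\}\,\nu(dr_e)\,d\phi .$$
Call $s_e=r_e-|\eta_e|$ the *slack* of $e$, and call $e$ *tight* if $s_e=0$. Let $d_s$ be the path metric with edge lengths $s_e$.

**Lemma 4.** Let $\alpha=1/(d2^d)$. For every edge set $A$, all $\kappa\in(0,1]$ and all $t>0$,
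$$\mu_N(s_e<\kappa\ \ \forall e\in A)\le (C\kappa^\alpha)^{|A|},\qquad 
\mu_N(r_e>t\ \ \forall e\in A)\le \big(C\rho(t)^{1-1/d}\big)^{|A|}.$$

*Proof.* Condition on the variables in two opposite coordinate hyperplanes of sites. The two halves of the torus then become independent, with mirror-image laws. So $\mu_N$ is reflection positive.

The chessboard estimate [B, Theorem 5.8] therefore applies. For events attached to distinct closed unit cubes, the probability of their intersection is at most the product of their norms. The norm of an event is the $N^d$-th root of the probability that its reflections occur in all unit cubes.

Choose $s_0>0$ with $\rho(s_0)>0$. Restricting heights to $[0,s_0]$ gives $Z_N\ge c^{N^d}$. To bound an unnormalized probability, use the gradients on a spanning tree as coordinates. A tree edge contributes at most $\int\rho$, and at most $2\kappa$ if we require $s_e<\kappa$. Any other edge contributes at most $1$, and at most $\rho(t)$ if we require $r_e>t$.

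The reflections of one edge form $(N/2)^{d-1}$ disjoint cycles of length $N$. They contain a forest with at least $N^d/2^d$ edges, which we extend to a spanning tree. Hence $\{s_e<\kappa\}$ has norm at most $C\kappa^{2^{-d}}$. Assigning $(x,x+e_j)$ to the cube $x+[0,1]^d$ produces at least $|A|/d$ cubes. This gives the first bound.

Now require $r_e>t$ on $k$ specified edges of a cube. Their reflections comprise $M=kN^d/2^{d-1}$ edges. Every nontrivial cut of the torus has at least $2d$ edges, so deleting these $M$ edges leaves at most $\max(1,M/d)$ components. Some spanning tree therefore uses at most $M/d$ of them. The norm is thus at most $C\rho(t)^{(1-1/d)k/2^{d-1}}$. Each edge of $A$ lies in exactly $2^{d-1}$ cubes, and multiplying over these cubes gives the second bound. ∎

The endpoints of $e=(x,x+e_j)$ are joined by $2d$ edge-disjoint paths of length at most $9$ in $B_2(x)$. These are the edge itself, its $2d-2$ plaquette detours, and one longer detour. Let $\ell_e$ be the minimum of $\sum r_{e'}$ over these paths. Then $|\eta_e|\le\ell_e$. If the edges of $A$ have disjoint path families, Lemma 4 gives
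$$\mu_N(\ell_e>t\ \ \forall e\in A)\le (Ct^{-\theta})^{|A|},\qquad \theta=(2d-2)\beta>d\ge2. \tag{1}$$

Given $r$ and the heights outside a finite proper subset $\Lambda$, the heights in $\Lambda$ are uniform on a bounded open convex polytope $P_\Lambda$. Call a measure with this property *locally uniform*. Under such a measure, almost surely no two edges define the same hyperplane in $\mathbb R^\Lambda$.

Lemma 4 gives tightness, so torus states exist. Passing to a further subsequence, we regard a torus state as a translation-invariant law of $(\eta,r)$.

Lemma 4 and (1) concern open events, so they pass to the limit. In particular, all slacks are positive. The uniform kernels are local and continuous at such configurations, so torus states are locally uniform. So are almost all of their ergodic components [Ge, Chapter 14]. Forgetting $r$ maps this ergodic decomposition to that of the law of $\eta$.

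## 3. Calculus on polytopes

Let $P\subset\mathbb R^n$ be a bounded open convex polytope, with the uniform probability measure. We write $D$ for differentiation in the height variables. A field $w\in H^1(P;\mathbb R^n)$ is *tangent* if its normal trace vanishes. Put $\delta w=-\sum_i\partial_iw_i$.

**Lemma 5.**

(i) If $w$ is tangent and $\Phi\in H^1(P)$, then $E[\Phi\,\delta w]=E[w\cdot D\Phi]$, and
$$E(\delta w)^2=E\sum_{i,j}\partial_iw_j\,\partial_jw_i\le E|Dw|^2 .$$

(ii) For $\Phi\in H^1(P)$ there is a tangent $w$ with
$$E|Dw|^2=E[w\cdot D\Phi]=\operatorname{Var}\Phi,\qquad E|w|^2\le(\operatorname{diam}P)^2\operatorname{Var}\Phi .$$

(iii) Let $h\in H^1(P)$ have zero trace on a union $\Sigma$ of facets. Suppose that the ray from a uniform point, in some fixed direction, exits through $\Sigma$ with probability $p$. Then
$$p\,Eh^2\le5(\operatorname{diam}P)^2E|Dh|^2 .$$

*Proof.* We use two classical facts about bounded convex domains. First, $\operatorname{Var}h\le(\operatorname{diam}P)^2E|Dh|^2$ [PW]. Second, solutions of the Neumann problem with $L^2$ data belong to $H^2$ [Gr, Theorem 3.2.1.3].

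(i) The first identity is the divergence theorem. For smooth $w$, the difference of the integrands in the second identity is the divergence of $w\operatorname{div}w-(w\cdot D)w$. This field has zero normal component on each facet, because the facet is flat and $w$ is tangent to it.

It remains to approximate a tangent $H^1$ field by smooth tangent fields. First truncate $w$ radially to make it bounded. Next multiply by logarithmic cutoffs that vanish near the faces of codimension at least two. These cutoffs tend to $1$, and their gradients tend to $0$ in $L^2$. A partition of unity now reduces the problem to balls and half-balls. In a half-ball, extend the normal component oddly and the other components evenly, and mollify.

(ii) Solve $-\Delta u=\Phi-E\Phi$ with Neumann boundary condition, and put $w=Du$. Apply (i), noting that $Dw$ is symmetric. The last bound follows from the Poincaré inequality.

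(iii) Put $b=\operatorname{diam}P$, and let $A$ be the exit event. Integration along chords gives $\|h\mathbf 1_A\|_2\le b\|Dh\|_2$. Hence
$$\sqrt p\,|Eh|\le\|h\mathbf 1_A\|_2+\|h-Eh\|_2\le2b\|Dh\|_2 .$$
Now use $Eh^2=(Eh)^2+\operatorname{Var}h$. ∎

Fix a locally uniform $\mu$. A family $v=(v_x)$ of integrable functions of $(\eta,r)$ is **admissible** if:

- each $v_x$ is in $H^1$ on almost every $P_\Lambda$, with gradient $Dv_x=(\partial_zv_x)_z\in L^2(\mu;\ell^2)$;
- $\nabla_ev$ has zero trace on the facets where $e$ is tight.

These conditions can be checked on the one-site segments $P_{\{z\}}$. On almost every such segment, each $v_x$ must be absolutely continuous with derivative $\partial_zv_x$. Also, $\nabla_ev$ must tend to zero at an endpoint where $e$ is tight. Admissibility is therefore preserved by truncation, by smooth Lipschitz maps, and by products of bounded families.

Suppose $v_0=0$ and the integrability conditions hold. Integration by parts on the segments shows that admissibility is then equivalent to
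$$E[\nabla_ev\;\partial_z\psi]=-E[\psi\;\partial_z\nabla_ev]\qquad\text{for all }z,e,\psi. \tag{2}$$
Here $\psi$ ranges over bounded local $C^1$ functions with bounded derivatives that vanish whenever an edge at $z$ other than $e$ has sufficiently small slack.

## 4. The coercivity estimate

**Proposition 6.** There is $q\in(1,2)$ with the following property. Let $\mu$ be $\mu_N$, or almost any ergodic component of a torus state. Then every admissible $v$ satisfies
$$\|\nabla_ev\|_{L^q(\mu)}^2\le C\sum_{e'}\omega(e,e')\,E|D\nabla_{e'}v|^2,\qquad \omega(e,e')=(1+\operatorname{dist}(e,e'))^{-d-1}.$$
The constant may depend on the component. In particular, if $D(v_x-v_y)=G_x-G_y$ for all $x,y$, then
$$\sum_e\|\nabla_ev\|_q^2\le C\sum_xE|G_x|^2 . \tag{3}$$

*Proof.* The probability estimates below hold both for $\mu_N$ and for torus states.

**Step 1: conductances.** For $e\in\mathcal E(\Lambda)$ and $S\subset\Lambda$, take a uniform point of $P_\Lambda$ and raise all heights in $S$ at unit speed. Consider the probability that $e$ becomes tight strictly before every other edge. Let $p_\Lambda(e)$ be its maximum over $S$, and put
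$$a_\Lambda(e)=p_\Lambda(e)/(\operatorname{diam}P_\Lambda)^2 .$$
This quantity does not depend on the heights in $\Lambda$. By Lemma 5(iii), $E[a_\Lambda(e)(\nabla_ev)^2]\le5E|D\nabla_ev|^2$.

Let $a_e$ be the sum of $n^{-d-2}a_\Lambda(e)$ over all cubes $\Lambda$ of radius $n\ge1$ with $e\in\mathcal E(\Lambda)$. On the torus, restrict to $n\le N/4$ and add $a_{T\setminus\{0\}}(e)$. The weights have bounded sum. Hence, under any locally uniform measure,
$$E[a_e(\nabla_ev)^2]\le CE|D\nabla_ev|^2 . \tag{4}$$

**Step 2: every site can escape.** Almost surely, every $x\in\Lambda$ is joined to $\Lambda^c$ by edges with $p_\Lambda(e)\ge1/|\mathcal E(\Lambda)|$.

Otherwise the component $S$ of $x$ formed by such edges lies in $\Lambda$. Raising $S$ almost surely makes exactly one of its boundary edges tight first. Some boundary edge is selected with probability at least $1/|\mathcal E(\Lambda)|$, a contradiction.

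**Step 3: good blocks.** Fix $\kappa,K>0$ and an integer $R\ge3$. With $\Lambda=B_{2R}(z)$, call $z$ *good* if:

1. $\ell_e\le\kappa R/8$ for all edges in $B_R(z)$;
2. $d_s(x,\Lambda^c)\ge\kappa R/2$ for all $x\in B_R(z)$;
3. $r_e\le K$ for all $e\in\mathcal E(\Lambda)$;
4. $s_e\ge1/K$ for all $e\in\mathcal E(\Lambda)$.

*Claim.* There is $p_0=p_0(\kappa,K,R)>0$ such that, if $z$ is good, the edges inside $\Lambda$ with $p_\Lambda(e)>p_0$ connect all sites of $B_R(z)$.

An edge inside $\Lambda$ that defines a facet of $P_\Lambda$ has $p_\Lambda(e)>0$. To see this, start near the relative interior of the facet and raise the higher endpoint.

Suppose such edges fail to connect the endpoints $x,y$ of an edge $e$ in $B_R(z)$. Let $S$ be the component of $x$. A polytope is determined by its facet inequalities, so $P_\Lambda$ is a product of polytopes in $\mathbb R^S$ and $\mathbb R^{\Lambda\setminus S}$. Its closure contains both $\phi$ and $\phi+d_s(\cdot,\Lambda^c)$. It therefore contains $\phi+\mathbf 1_S\,d_s(\cdot,\Lambda^c)$.

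Since $|\eta_e|\le\ell_e$ throughout the closure, we get $d_s(x,\Lambda^c)\le2\ell_e$. This contradicts conditions 1 and 2. So the edges with $p_\Lambda(e)>0$ give the required connections.

Conditions 1–4 define a compact set of local configurations. On this set, $\operatorname{vol}P_\Lambda$ is continuous and positive. The events defining $p_\Lambda(e)$ are given by strict affine inequalities, so $p_\Lambda(e)$ is lower semicontinuous by Fatou's lemma. The configurations for which the threshold $1/k$ works thus form an increasing open cover as $k\to\infty$. Compactness proves the claim.

Next we bound the probability of bad sites. If condition 2 fails, some self-avoiding $R$-step path from $B_R(z)$ has at least $R/2$ edges with slack below $\kappa$. By Lemma 4 and (1), for small $\kappa$ the four failure probabilities are at most
$$CR^d(\kappa R)^{-\theta},\qquad CR^d(4d)^R(C\kappa^\alpha)^{R/2},\qquad CR^d\rho(K)^{1-1/d},\qquad CR^dK^{-\alpha}.$$
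For failures of one type at centres at mutual distance at least $6R$, the same union bounds give the product of these bounds.

Choose $\kappa$ small, then $R$ large, then $K$ large. Since $\theta>d$, all four bounds can be made smaller than any given $\delta_1>0$. Among $k$ bad centres, at least $k/4$ share a failure type. So $k$ given centres at mutual distance at least $6R$ are all bad with probability at most
$$4\cdot2^k\delta_1^{k/4}. \tag{5}$$

**Step 4: joining the endpoints of an edge.** Fix $e=(x,y)$. Associate to $k\in\mathbb Z^d$ the centre $x+Rk$ and the cell $x+Rk+[-R/2,R/2)^d$. Call $k$ good or bad according to its centre. Call two indices $*$-adjacent if their sup-distance is $1$.

For $j\ge1$, put $n=(j+3)R$; on the torus we require $n\le N/4$. Within $\{|k|_\infty\le j\}$, let $\mathcal C$ consist of $0$ and all indices reachable from $0$ by a $*$-path whose other vertices are bad. Let $H_j$ be the event that $\mathcal C\subset\{|k|_\infty<j\}$.

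If $H_j$ fails, one of at most $3^{dj}$ self-avoiding paths contains $j$ bad indices. At least $j/6^d$ of them are congruent modulo $6$. Taking $\delta_1$ small in (5) gives $\mu(H_j^c)\le C2^{-j}$.

Suppose $H_j$ holds. Consider the indices outside $\mathcal C$ that are $*$-adjacent to it and joined to infinity by a nearest-neighbour path avoiding it. They are all good, and they form a connected set by Kesten's boundary lemma [T]. The cubes $B_R(x+Rk)$ of neighbouring indices overlap. By Step 3, all sites in the cells of these indices are therefore connected, within $B_n(x)$, by edges with $a_{e'}\ge c$.

Apply Step 2 to $\Lambda=B_n(x)$. The escape paths from $x$ and $y$ start in cell $0$. Each enters one of the cells above just after its last visit to $\mathcal C$. Also, every site of $\Lambda$ is within $n+1$ steps of a frozen height, so
$$\operatorname{diam}P_\Lambda\le Cn^{C}L_n,\qquad L_n=1+\max_{e'\in\mathcal E(\Lambda)}\ell_{e'} .$$
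Thus $x$ and $y$ are joined in $B_{n+1}(x)$ by a simple path on which
$$a_{e'}\ge c\,n^{-C}L_n^{-2}. \tag{6}$$

Let $n_e$ be the first such $n$. If there is none on the torus, put $n_e=N$. In that case Step 2 with $\Lambda=T\setminus\{0\}$ joins both $x$ and $y$ to $0$, and again gives (6). In all cases $\mu(n_e\ge n)\le Ce^{-cn}$.

**Step 5: moments.** Let $M_e$ be the infimum of $\sum_{e'}(\omega(e,e')a_{e'})^{-1}$ over simple paths from $x$ to $y$. By Cauchy–Schwarz,
$$(\nabla_ev)^2\le M_e\sum_{e'}\omega(e,e')\,a_{e'}(\nabla_{e'}v)^2 . \tag{7}$$
By (6), $M_e\le Cn_e^CL_{n_e}^2$.

Choose $\gamma>0$ and $\theta'$ with $2+2\gamma<\theta'<\theta$. By (1), $\|L_n\|_{\theta'}\le Cn^C$. Hölder's inequality and the exponential tail of $n_e$ now give $EM_e^{1+\gamma}\le C$. Since $M_e$ is translation covariant, this moment is finite, uniformly in $e$, under almost every ergodic component.

Define $q$ by $2/q=1+1/(1+\gamma)$. Apply Hölder's inequality to (7) and use (4). ∎

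## 5. Proof of Theorem 1

### Upper bound

Let $\Phi(\eta,r)$ be $C^1$ in $\eta$, with $|\partial\Phi/\partial\eta_e|\le g_e$. Put $S=E\operatorname{Var}(\Phi\mid r)$, which is finite by (1).

Given $r$, the field is uniform on a polytope in the hyperplane $\{\sum_x\phi_x=0\}$. Take $w$ from Lemma 5(ii). It is measurable in $r$, being the limit of polynomial Galerkin approximations.

The facets of an edge $(x,y)$ have normal $\mathbf 1_y-\mathbf 1_x$. So tangency says exactly that $w$ is admissible. By (3),
$$S=E[w\cdot D\Phi]\le\sum_eg_e\|\nabla_ew\|_q\le C\|g\|_2\sqrt S .$$
Therefore
$$E\operatorname{Var}(\Phi\mid r)\le C\sum_eg_e^2 . \tag{8}$$

Put $u=(-\Delta)^{-1}f$. Then $\langle f,\phi\rangle=\sum_e\nabla_eu\,\eta_e$. This variable has conditional mean zero by symmetry, and $\sum_e(\nabla_eu)^2=\langle f,u\rangle$. So (8) gives the upper bound.

### Admissible coordinates

Fix an integer $m\ge3$ with $\alpha(m-1)>2$. Fix $\kappa_0\in(0,1]$ so small that, with probability at least $3/4$, all edges at a given site have slack at least $\kappa_0$.

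Let $\kappa_x$ be the minimum of $\kappa_0$ and the $m$-th smallest of the distances $d_s(x,y)$, counting $y=x$. Define
$$\pi_x(y)=\frac{(\kappa_x-d_s(x,y))_+}{\sum_z(\kappa_x-d_s(x,z))_+}.$$

The support of $\pi_x$ is connected, contains $x$, and has fewer than $m$ sites. The numerators are Lipschitz functions of the slacks in $B_m(x)$, and the denominator is at least $\kappa_x$. So $|D\pi_x(y)|\le C/\kappa_x$.

If $\kappa_x<t\le\kappa_0$, some tree with $m-1$ edges containing $x$ has all slacks below $t$. By Lemma 4, this has probability at most $Ct^{\alpha(m-1)}$. Hence $E\kappa_x^{-2}\le C$.

When a single edge $(x,x')$ is tight, we have $d_s(x,\cdot)=d_s(x',\cdot)$ and $\kappa_x>0$. Then $\pi_x=\pi_{x'}$. Thus $(\pi_x(y))_x$ is admissible for each $y$. This holds under $\mu_N$ and under almost every component of a torus state.

### Lower bound

Put $w_x=\sum_y\pi_x(y)u_y$. Since $Dw_x=\sum_yD\pi_x(y)(u_y-u_x)$, we have $\sum_xE|Dw_x|^2\le C\langle f,u\rangle$.

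The probability kernel $E\pi_0(\cdot)$ has mass at least $3/4$ at $0$. Its Fourier transform therefore has real part at least $1/2$, and $E\langle f,w\rangle\ge\frac12\langle f,u\rangle$.

Subtract from $w$ its spatial average. This preserves both bounds and makes $w$ a tangent field in the hyperplane. Lemma 5(i) gives
$$\tfrac14\langle f,u\rangle^2\le\big(E[\langle f,\phi\rangle\,\delta w]\big)^2\le C\langle f,u\rangle\operatorname{Var}\langle f,\phi\rangle .\qquad∎$$

## 6. A variance inequality in infinite volume

An *admissible pair* $(v,G)$ consists of an admissible family $v$ with $v_0=0$ and elements $G_x\in L^2(\mu;\ell^2)$ such that
$$Dv_x=G_x-G_0,\qquad \|G\|^2:=\sum_xE|G_x|^2<\infty .$$
For finitely supported $(g_e)$, put $F=\sum_eg_e\eta_e$ and $L(v)=\sum_eg_e\nabla_ev$.

**Lemma 7.** Under almost every ergodic component of a torus state $\mu$, for all such $g$,
$$EF^2\le\sup_{(v,G)}\big(2EL(v)-\|G\|^2\big).$$

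*Proof.* By (1) and (3), both sides are squares of finite seminorms in $g$. It therefore suffices to treat each $g$ with rational entries.

On the torus, let $w$ be the field from Lemma 5(ii) for $F$. Then
$$E_N\Big[F^2+\sum_x|Dw_x|^2-2L(w)\ \Big|\ r\Big]=0. \tag{9}$$
By (8) and (3), $\sum_xE_N|Dw_x|^2$ is bounded, and each $w_x-w_0$ is bounded in $L^q$. Along a subsequence, the variables $(\eta,r,(w_x-w_0)_x,(\partial_zw_x)_{x,z})$ converge in law in the product topology. Call the limit $(\eta,r,\hat v,\hat G)$.

Let $(v,G)$ be the conditional expectation of $(\hat v,\hat G)$ given $(\eta,r)$. Identity (2) passes to the limit by uniform integrability. Together with Fatou's lemma, this shows that $(v,G)$ is an admissible pair for $\mu$. It is then an admissible pair for almost every component.

It remains to pass (9) to the components. Let $\Phi$ be a finite vector of bounded local $C^1$ functions with bounded derivatives. Let $\Phi_n$ be the average of its translates over $B_n(0)$. Let $\zeta$ be a Lipschitz function with values in $[0,1]$. By (8), for all sufficiently large $N$,
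$$E_N\big|\zeta(\Phi_n)-\zeta(E_N[\Phi_n\mid r])\big|^2\le Cn^{-d}. \tag{10}$$

Put $Q_A=\min\big(A,\ F^2+\sum_{|x|,|z|\le A}(\partial_zw_x)^2\big)$. By (9),
$$E_N\big[\zeta(E_N[\Phi_n\mid r])\,(Q_A-2L(w))\big]\le0 .$$
For fixed $A$, the second factor is bounded in $L^q$. By (10), we may replace the first factor by $\zeta(\Phi_n)$. The error tends to zero as $n\to\infty$, uniformly in large $N$.

Let $N\to\infty$, then $n\to\infty$, then $A\to\infty$. Write $\mathcal I$ for the invariant $\sigma$-field of $(\eta,r)$. The ergodic theorem gives
$$E\Big[\zeta(E[\Phi\mid\mathcal I])\Big(F^2+\sum_x|\hat G_x|^2-2L(\hat v)\Big)\Big]\le0 .$$
The variables $E[\Phi\mid\mathcal I]$ generate $\mathcal I$ up to null sets. By Jensen's inequality,
$$E\Big[F^2+\sum_x|G_x|^2-2L(v)\ \Big|\ \mathcal I\Big]\le0 .\qquad∎$$

## 7. Proof of Theorem 2

Fix an ergodic component for which Proposition 6 and Lemma 7 hold and $E\kappa_0^{-2}<\infty$, where $\kappa_0$ here means $\kappa_x$ at $x=0$. Let $\tau_x$ denote translation. Repeated indices $i,j$ are summed.

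### The matrix

Put $X_x=\sum_yy\,\pi_x(y)=x+\xi\circ\tau_x$. Its coordinates are admissible families, and $|\xi|\le m$.

Let $\mathcal S$ be the space of bounded functions $h$ for which $(h\circ\tau_x)_x$ is admissible. Let $J^j$ be the projection of $D\xi^j$ onto the orthogonal complement of $D\mathcal S$ in $L^2(\mu;\ell^2)$. Define
$$\bar a_{ij}=E\langle J^i,J^j\rangle=E\langle D\xi^i,J^j\rangle .$$

Choose $h_n\in\mathcal S^d$ with $D(\xi^j+h_n^j)\to J^j$, and put $Y^n_x=X_x+h_n\circ\tau_x$. For $p\in\mathbb R^d$ we have $E\nabla_j(p\cdot Y^n)=p_j$. Apply Proposition 6 to $p\cdot Y^n$ and let $n\to\infty$. This gives $|p|^2\le C\,p\cdot\bar ap$, so $\bar a$ is positive definite.

Let $J^j_x$ be the translate of $J^j$, with $z$-th entry $(J^j)_{z-x}\circ\tau_x$. If $w$ is bounded, admissible and finitely supported, then $\sum_xw_x\circ\tau_{-x}\in\mathcal S$. Orthogonality and stationarity give
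$$\sum_xE\langle J^j_x,Dw_x\rangle=0. \tag{11}$$

Fix $g$. Write $F_\varepsilon=F_\varepsilon(g)$ and $\sigma^2=\sigma^2_{\bar a}(g)$. Let $L_\varepsilon$ be the functional associated with $F_\varepsilon$ in Section 6.

### The variance

We prove that
$$\limsup_{\varepsilon\to0}EF_\varepsilon^2\le\sigma^2. \tag{12}$$

By Lemma 7, choose pairs $(v,G)$, depending on $\varepsilon$, with
$$EF_\varepsilon^2\le2EL_\varepsilon(v)-\|G\|^2+\varepsilon .$$
By (3), $|EL_\varepsilon(v)|\le C\|G\|$. Hence $\|G\|$ is bounded.

The fields $b^\varepsilon_j(y)=\varepsilon^{-d/2}E\nabla_jv(\lfloor y/\varepsilon\rfloor)$ are then bounded in $L^2(\mathbb R^d)$. Take a sequence attaining the upper limit in (12), and a subsequence along which $b^\varepsilon\rightharpoonup b$. Summation by parts shows that $b$ is curl-free. So $b$ lies in the $L^2$ closure of $\{\nabla u:u\in C_c^\infty\}$. Also, $EL_\varepsilon(v)\to\int g\cdot b$.

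To prove (12), it now suffices to show
$$\liminf\|G\|^2\ge\int b\cdot\bar ab. \tag{13}$$

Fix $k\in C_c^\infty(\mathbb R^d;\mathbb R^d)$. Let $\Lambda$ be a lattice cube of side $O(1/\varepsilon)$ containing the $1/\varepsilon$-neighbourhood of $\varepsilon^{-1}\operatorname{supp}k$. Sums below are over $\Lambda$. Put
$$U_x=\varepsilon^{1-d/2}\Big(v_x-|\Lambda|^{-1}\sum_yv_y\Big).$$
By (3), Hölder's inequality and the discrete $\ell^q$ Poincaré inequality,
$$\varepsilon^d\sum_{e\subset\Lambda}E|\varepsilon^{-1}\nabla_eU|^q\le C,\qquad \varepsilon^d\sum_xE|U_x|^q\le C. \tag{14}$$

Let $W$ be $U$ truncated to $[-A,A]$. Neither subtracting the average nor truncating increases the sum of squared derivatives. Hence
$$\|G\|^2\ge\varepsilon^{d-2}\sum_xE|DW_x|^2\ge2\varepsilon^{d-1}\sum_xE\big[k_j(\varepsilon X_x)\langle J_x^j,DW_x\rangle\big]-\varepsilon^d\sum_xE\big|k_j(\varepsilon X_x)J^j_x\big|^2 .$$
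The subtracted term tends to $\int k\cdot\bar ak$.

Put $\Gamma^{ij}_x=\langle DX^i_x,J^j_x\rangle$. This field is stationary and integrable, with mean $\bar a_{ij}$. Apply (11) to $w_x=k_j(\varepsilon X_x)W_x$. The first term on the right becomes
$$-2\varepsilon^d\sum_xE\big[W_x\,\partial_ik_j(\varepsilon X_x)\,\Gamma_x^{ij}\big]. \tag{15}$$

We make three replacements in (15).

1. Replace $X_x$ by $x$. This costs $O(A\varepsilon)$.
2. Replace $\Gamma_x^{ij}$ by $\bar a_{ij}$. The bounded weights $Z_x=W_x\partial_ik_j(\varepsilon x)$ satisfy $\varepsilon^d\sum_xE|Z_{x+y}-Z_x|\to0$ for each fixed $y$, by (14). Since $\Gamma$ is stationary and integrable, and $Z$ is bounded, truncating $\Gamma$ shows that $\varepsilon^d\sum_xE|(Z_{x+y}-Z_x)\Gamma_x^{ij}|\to0$ as well. So we may replace $\Gamma_x^{ij}$ by its average over $B_n(x)$, for fixed $n$. By the ergodic theorem, this average tends to $\bar a_{ij}$ in $L^1$ as $n\to\infty$. The total cost is $o(1)$ for fixed $A$.
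3. Replace $W$ by $U$. By (14), this costs $O(A^{1-q})$, uniformly in $\varepsilon$.

Summation by parts shows that the resulting expression converges to $2\int k\cdot\bar ab$. Letting $A\to\infty$ gives
$$\liminf\|G\|^2\ge\int(2k\cdot\bar ab-k\cdot\bar ak).$$
Let $k\to b$ in $L^2$. This proves (13), and hence (12).

### Gaussianity

We use Stein's characterization of the normal law. For $u\in C_c^\infty(\mathbb R^d)$ and fixed $n$, put $w_x=\varepsilon^{d/2-1}u(\varepsilon Y_x^n)$. This family is bounded, admissible and finitely supported.

Since $Y_x^n-x$ is bounded, summation by parts gives
$$L_\varepsilon(w)\longrightarrow\lambda:=\int g\cdot\nabla u,$$
uniformly over configurations. By stationarity,
$$\sum_xE|Dw_x|^2\longrightarrow E\big\langle D(\xi^i+h_n^i),D(\xi^j+h_n^j)\big\rangle\int\partial_iu\,\partial_ju .$$
Given $\gamma>0$, choose $\nabla u$ close to the $L^2$ maximizer in the definition of $\sigma^2$. Then choose $n$ large. Both limits are then within $\gamma$ of $\sigma^2$.

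If $\Lambda$ contains the support of $w$ and its neighbours, then $w$ is tangent to $P_\Lambda$. Lemma 5(i) and (12) give
$$\limsup E(F_\varepsilon-\delta w)^2\le\limsup\Big(EF_\varepsilon^2-2EL_\varepsilon(w)+\sum_xE|Dw_x|^2\Big)\le3\gamma .$$

Lemma 5(i) also gives $E[e^{itF_\varepsilon}\delta w]=itE[L_\varepsilon(w)e^{itF_\varepsilon}]$. Thus $\chi_\varepsilon(t)=Ee^{itF_\varepsilon}$ satisfies
$$\limsup_{\varepsilon\to0}\ \sup_{|t|\le t_0}\big|\chi_\varepsilon'(t)+t\sigma^2\chi_\varepsilon(t)\big|\le\sqrt{3\gamma}+t_0\gamma .$$
Since $\gamma$ is arbitrary and $\chi_\varepsilon(0)=1$, we obtain $\chi_\varepsilon(t)\to e^{-\sigma^2t^2/2}$. ∎

## 8. Proof of Theorem 3

Let $V$ be convex, and let $Q_n=\{0,\dots,n\}^d$. For a gradient measure $\mu$, let $H_n(\mu)$ be the relative entropy of its marginal on $Q_n$ with respect to $\prod_{e\subset Q_n}\rho(\eta_e)\,d\phi$. For translation-invariant $\mu$, the specific free energy is $\mathrm{SFE}(\mu)=\lim|Q_n|^{-1}H_n(\mu)$.

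We use the following results of Sheffield [Sh, Chapters 2, 3 and 8], which allow $V$ to take the value $\infty$.

- The SFE of a measure is the average of the SFE of its ergodic components.
- For real heights, exactly one ergodic measure minimizes the SFE at slope zero. It is a Gibbs measure, denoted $\mu_V$.

When $V$ is finite, $\mu_V$ is moreover the only ergodic zero-slope Gibbs measure of finite SFE [Sh, Chapter 6].

Let $\mu$ be a torus state. By (8) and Fatou's lemma, its average gradients over large cubes tend to zero in $L^2$. So almost all its components have slope zero. We show that $\mu$ minimizes the SFE.

Let $Z_N^{\rm f}$ and $Z_N^0$ be the partition functions on $Q_N$ with free and zero boundary conditions. By Prékopa's theorem, the interior partition function is log-concave in the boundary values. It is also even, so it is largest at zero. Integrating the boundary values along a spanning tree of the boundary gives $Z^{\rm f}_N\le e^{CN^{d-1}}Z_N^0$.

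View $T$ as $Q_N$ with opposite faces identified. Substitute $\phi=(1-1/N)\phi^0+\psi$. Here $\phi^0$ vanishes on the boundary, and $\psi$ is supported on the boundary with values in $[0,s_0/N]$. Convexity gives $V(\nabla_e\phi)\le V(\nabla_e\phi^0)+V(s_0)/N$. Therefore $Z_N\ge e^{-CN^{d-1}\log N}Z_N^0$.

Every translation-invariant $\mu'$ satisfies $H_N(\mu')\ge-\log Z_N^{\rm f}$. Combining the three bounds gives
$$\limsup_N\big(-N^{-d}\log Z_N\big)\le \mathrm{SFE}(\mu'). \tag{16}$$

Pack $k=\lfloor N/(n+1)\rfloor^d$ disjoint copies of $Q_n$ into $T$. Contract each copy and choose a spanning tree of the resulting graph. It has at most $k+CnN^{d-1}$ edges. Compare $\mu_N$ with the product of its cube marginals and the densities $\rho/\int\rho$ on these edges. Relative entropy is nonnegative and $V\ge0$, so
$$kH_n(\mu_N)\le-\log Z_N+C(k+nN^{d-1}).$$

Lower semicontinuity of entropy and (16) give $H_n(\mu)\le|Q_n|\,\mathrm{SFE}(\mu')+C$. Hence $\mathrm{SFE}(\mu)\le\mathrm{SFE}(\mu')$ for every $\mu'$. Almost every component of $\mu$ is therefore a zero-slope minimizer, and $\mu=\mu_V$.

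Thus $\mu_N\to\mu_V$, and Theorem 2 applies to $\mu_V$. This measure is invariant under the lattice symmetries, and $\sigma^2_{\bar a}$ determines $\bar a$. So $\bar a$ is scalar. ∎

## 9. A consequence for infinitely divisible priors

Consider a symmetric infinitely divisible law with a bounded density. Suppose its Lévy density $\lambda$ is nonincreasing on $(0,\infty)$, and that $\int_1^\infty s^\gamma\lambda(s)\,ds<\infty$ for some $\gamma>0$.

The law is unimodal by Medgyessy's theorem [Sa, §54]. It has a finite $\gamma$-th moment by the tail theorem of Kruglov used in [H]; see [Sa, Theorem 25.3]. Its density, normalized to equal $1$ at the origin, therefore satisfies (A) with $\beta=1+\gamma$.

So Theorem 2 applies to every symmetric stable difference prior, including the Cauchy prior. It also applies directly to the anisotropic total variation and $\ell_p$ priors. In one dimension, non-Gaussian stable difference priors converge to jump processes. In every dimension $d\ge2$, the ergodic states of Theorem 2 converge instead to Gaussian fields.

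The same holds for posteriors. Observe finitely many of the variables $F_\varepsilon(g)$ with additive nondegenerate Gaussian noise. The likelihood is bounded, continuous and positive. The finite-dimensional distributions of the posterior therefore converge to those of the Gaussian posterior with GFF prior.
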